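\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\Khr}{\mathit{Khr}}
\newcommand{\AKh}{\mathit{AKh}}
\newcommand{\AHI}{\mathit{AHI}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\HFL}{\widehat{\mathit{HFL}}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\rk}{\operatorname{rank}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\title[Granny knots and $(2,2n)$ torus links]{Khovanov homology detects the granny knots and the $(2,2n)$ torus links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

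\begin{abstract}
We prove that a knot whose rational Khovanov homology has dimension at most six is the unknot, a trefoil, the figure eight, or a cinquefoil. We also prove that Khovanov homology detects the granny knots, that it detects the torus link $T(2,n)$ for every even $n\neq0$, and that it detects $T(2,n)$ among periodic knots for every odd $n$. The proofs use the spectral sequences of Dowlin and Nahm, fixed points of genus two monodromies, and a rigidity theorem for thin link Floer complexes.
\end{abstract}

\maketitle

\section{Introduction}

The Khovanov homology
\[\Kh(L)=\bigoplus_{h,j}\Kh^{h,j}(L)\]
of an oriented link $L\subset S^3$ categorifies its Jones polynomial. It \emph{detects} $L$ if no other link has the same bigraded group. Kronheimer and Mrowka showed that it detects the unknot \cite{KM}, and Baldwin and Sivek showed that the trefoils are the only knots with $\Kh(K)\cong\Z^4\oplus\Z/2\Z$ \cite{BS22}. It has since been shown to detect the figure eight \cite{BDLLS}, the cinquefoils $T(2,\pm5)$ \cite{BHS}, and $5_2$ \cite{BS25}. To our knowledge this list is complete up to mirroring; compare \cite{HKST}. The trefoil theorem, unlike its successors, makes no reference to gradings. It suggests two questions.

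\begin{question}\label{q:small}
Which knots have the smallest Khovanov homology?
\end{question}

\begin{question}\label{q:torus}
Does Khovanov homology detect $T(2,n)$ for every $n$?
\end{question}

Our first result extends the trefoil theorem, and needs neither gradings nor torsion.

\begin{theorem}\label{thm:six}
A knot $K$ satisfies $\dim\Kh(K;\Q)\leq6$ if and only if it is the unknot, a trefoil, the figure eight, or a cinquefoil.
\end{theorem}

In particular, $\Kh(K)\cong\Z^6\oplus(\Z/2\Z)^2$ characterizes the last three of these knots. The results of \cite{BDLLS,BHS} assume that the reduced homology lies on a single diagonal.

Our second result adds two knots to the list above, the first composite ones. Throughout, $\F=\Z/2\Z$.

\begin{theorem}\label{thm:granny}
Let $G$ be the granny knot $T(2,3)\#T(2,3)$ or its mirror. If $\Kh(K;\F)\cong\Kh(G;\F)$ as bigraded vector spaces, then $K=G$.
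\end{theorem}

For even $n$, Question \ref{q:torus} had been answered for $|n|=2$ \cite{BSX}, $|n|=4$ \cite{XZ22}, $|n|=6$ \cite{Martin}, and $|n|=8,10$ \cite{BD}. We settle the remaining even cases.

\begin{theorem}\label{thm:even}
Let $n\neq0$ be even, and give $T(2,n)$ any orientation. If $\Kh(L;\F)\cong\Kh(T(2,n);\F)$ as bigraded vector spaces, then $L=T(2,n)$.
\end{theorem}

For odd $n$ we need a symmetry. A knot is \emph{periodic} if it is preserved by a nontrivial finite order rotation of $S^3$ whose axis it does not meet.

\begin{theorem}\label{thm:odd}
Let $n$ be odd with $|n|\geq3$. If $K$ is periodic and $\Kh(K)\cong\Kh(T(2,n))$ as bigraded groups, then $K=T(2,n)$.
\end{theorem}

We have not been able to remove the periodicity hypothesis, so Question \ref{q:torus} remains open for odd $|n|\geq7$. This is also an obstacle to extending Theorem \ref{thm:six}, since $\Kh(T(2,7);\Q)$ has dimension eight.

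Each theorem rests on a statement about Floer homology, as we now explain.

\subsection{Small knots and knot Floer homology}
Dowlin's spectral sequence \cite{Dowlin} shows that a knot as in Theorem \ref{thm:six} has knot Floer homology of dimension at most five. Hedden and Watson treated dimension three \cite{HW}, and we prove the following.

\begin{theorem}\label{thm:five}
Suppose $K$ has genus $g\geq1$ and $\dim\HFK(K;\Q)\leq5$. Then $K$ is fibered. If $g\geq2$ then, after possibly mirroring, $\tau(K)=g$ and $\HFK(K;\Q)$ has a basis in (Maslov, Alexander) gradings
\[(0,g),\quad(-1,g-1),\quad(-2,0),\quad(1-2g,1-g),\quad(-2g,-g).\]
\end{theorem}

The Rasmussen invariant then forces $g\leq2$, and a theorem of Farber, Reinoso, and Wang \cite{FRW} finishes the proof.

\subsection{Granny knots and fixed points}
Theorem \ref{thm:granny} comes from the next result, which implies that knot Floer homology also detects the granny knots.

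\begin{theorem}\label{thm:hfk-granny}
Suppose $K$ is a fibered knot of genus two with
\[\tau(K)=2,\qquad\Delta_K(t)=(t-1+t^{-1})^2,\qquad\dim\HFK(K,1;\F)=2.\]
Then $K=T(2,3)\#T(2,3)$.
\end{theorem}

The idea of playing fixed points of the monodromy against the hyperelliptic involution is due to Baldwin, Hu, and Sivek \cite{BHS}. There is an extra difficulty in passing from Khovanov homology to Theorem \ref{thm:hfk-granny}. The known spectral sequences preserve the $\delta$-grading only up to a shift, so they do not directly separate $\tau=\pm2$ from $\tau=0$. We get around this by examining the differentials in the unreduced spectral sequence of Nahm \cite{Nahm}.

\subsection{Torus links and thin complexes}
Theorems \ref{thm:even} and \ref{thm:odd} both rely on the following inequality.

\begin{theorem}\label{thm:thin}
Suppose $L$ has two components, $n=|\lk(L)|\geq1$, and $\HFL(L;\F)$ is thin. Then $\dim\HFL(L;\F)\geq4n$. If equality holds, then $L$ is $T(2,\pm2n)$ as an unoriented link.
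\end{theorem}

Thin complexes of two-component links were studied by Ozsv\'ath and Szab\'o \cite{OS}, and were used for $n=4,5$ by Binns and Dey \cite{BD}. We show instead that in the case of equality the Alexander polynomial is a sum of $n$ monomials, and that the full link Floer complex forces these to lie along one diagonal. The last step, which produces an annulus bounded by $L$, is as in work of Binns and Martin \cite{BM}.

To deduce Theorem \ref{thm:odd} we pass to the quotient knot and bound its annular Khovanov homology by localization, as is done for $n=5$ in \cite{BHS}. For period two, Theorem \ref{thm:thin} then identifies the link formed by the quotient and the axis. It replaces the computer calculation in \cite{BHS} and works for all $n$.

\subsection{Organization}
Section \ref{sec:background} collects the results we quote. Section \ref{sec:small} proves Theorems \ref{thm:five} and \ref{thm:six}, and Section \ref{sec:granny} proves Theorems \ref{thm:hfk-granny} and \ref{thm:granny}. Section \ref{sec:thin} proves Theorems \ref{thm:thin} and \ref{thm:even}. We prove Theorem \ref{thm:odd} in Section \ref{sec:periodic}.

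\section{Background}\label{sec:background}

\subsection{Khovanov homology}
We write $\Khr$ for reduced Khovanov homology, set $\delta=j/2-h$, and call a group \emph{thin} if it lies in one $\delta$-grading. Over $\F$, the group $\Kh(L;\F)$ is the sum of two copies of $\Khr(L;\F)$, shifted by $\pm1$ in $j$ \cite{Shu14}. Each therefore determines the other.

The Jones polynomial $V_L$ determines the number of components of $L$, and the linking number when there are two. For a knot,
\[V_K'(1)=0,\qquad V_K''(1)=-3\Delta_K''(1),\qquad|V_K(-1)|=|\Delta_K(-1)|=\det(K).\]

Over $\Q$, Lee's deformation of the Khovanov complex of a knot is a free graded complex over $\Q[X]$. It is homotopy equivalent to the sum of one copy of $\Q[X]$, whose grading records the Rasmussen invariant $s(K)$, and complexes
\[\Q[X]\xrightarrow{X^{a_i}}\Q[X],\qquad a_i\geq1,\quad i=1,\dots,m.\]
Setting $X=0$ gives $\Khr$, and setting $X^2=0$ gives $\Kh$; see \cite{Kho}. Hence
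\begin{equation}\label{eq:dims}
\dim\Khr(K;\Q)=1+2m,\qquad\dim\Kh(K;\Q)=2+2\sum_i\min(a_i,2).
\end{equation}
Moreover $V_K(t)=t^{s/2}+\sum_i\pm t^{p_i}(1-t^{a_i})$ for some integers $p_i$, so $V_K'(1)=0$ gives
\begin{equation}\label{eq:s}
|s(K)|\leq2\sum_ia_i.
\end{equation}

\subsection{Link Floer homology}
A link $L=K_1\cup\dots\cup K_\ell$ has a link Floer complex $C(L)$, free over $R=\F[U_1,V_1,\dots,U_\ell,V_\ell]$, with a Maslov grading $M$ and Alexander gradings $A_i$ \cite{OS,Zemke}. The variables $U_i$ and $V_i$ have $(M,A_i)$-degrees $(-2,-1)$ and $(0,1)$. Thus every variable, like the differential, lowers $\delta=M-\sum A_i$ by one.

We always take a minimal model, so that $C(L)=\HFL(L)\otimes R$ and $\partial$ has no constant terms. If $\HFL(L)$ is thin, then $\partial$ is linear in the variables. For knots we also use the complex over $\Q[U,V]$. It is symmetric under exchanging $U$ with $V$ and $A$ with $-A$, and mirroring dualizes it. Setting $U=0$ and $V=1$ gives the \emph{vertical complex}, whose homology is one-dimensional and lies in Maslov grading $0$.

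For a two-component link we use the following standard facts \cite{OS,Zemke}.
\begin{enumerate}
\item[(F1)] The graded Euler characteristic of $\HFL(L)$ is $(1-x)(1-y)\Delta_L(x,y)$, up to a unit. The support of $\HFL(L)$ is symmetric about the origin, and reversing $K_2$ negates $A_2$.
\item[(F2)] Multiplication by $U_1V_1+U_2V_2$ is null-homotopic on $C(L)$.
\item[(F3)] Choose $X_i\in\{U_i,V_i\}$ for $i=1,2$. After inverting $X_1X_2$, the complex $C(L)$ computes $\mathit{HF}^-(S^3)$ with two basepoints. Its homology is then the corresponding localization of the domain $R/(U_1V_1+U_2V_2)$.
\item[(F4)] Setting $V_2=1$ and the other variables to $0$ gives a complex with homology $\HFK(K_1)\otimes\F^2$, with $A_1$ shifted by $\pm\lk(L)/2$.
\item[(F5)] The largest value of $A_1+A_2$ on $\HFL(L)$ is $1-\chi/2$, where $\chi$ is the largest Euler characteristic of a Seifert surface without closed components \cite{Ni06}.
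\end{enumerate}

Knot Floer homology detects the genus $g$, and $K$ is fibered if and only if $\HFK(K,g)$ is one-dimensional \cite{Ghi,Ni07}. A fibered knot with $\tau=g$ is strongly quasipositive and supports the tight contact structure \cite{Hedden}. It therefore has $s=2g$ \cite{Pla}, and its monodromy is right-veering \cite{HKM}.

We need two more theorems of Ni.

\begin{theorem}[{\cite[Theorems 1.1 and 4.3]{Ni21}}]\label{thm:ni-next}
Let $K$ have genus $g>0$, and work over $\Q$. Suppose either that $\HFK(K,g)$ lies in Maslov gradings of one parity, or that $g>2$ and $\HFK_{d\pm1}(K,g)=0$. Then
\[\dim\HFK_{d-1}(K,g-1)\geq\dim\HFK_d(K,g).\]
\end{theorem}

\begin{theorem}[{\cite{Ni22}; see also \cite{GS}}]\label{thm:ni-fixed}
If $K\subset S^3$ is fibered of genus $g$ and $\dim\HFK(K,g-1;\F)=r$, then its monodromy is freely isotopic to a map with at most $r-1$ fixed points.
\end{theorem}

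\subsection{Spectral sequences}
Dowlin \cite{Dowlin} proved that
\begin{equation}\label{eq:dowlin}
\dim\HFK(K;\Q)\leq\dim\Khr(K;\Q).
\end{equation}
Over $\F$ we use the work of Nahm. Let $C'(L)$ be the $\delta$-graded complex obtained from $C(L)$ by setting $U_i=V_i=X_i$ for all $i$. For a knot it is also graded by $A$ mod $2$, with $X_1$ odd. Write $\overline L$ for the mirror of $L$.

\begin{theorem}[{\cite[Theorem 1.2]{Nahm}}]\label{thm:nahm}
There are spectral sequences, induced by cubes of resolutions, from the $E_2$ pages
\[\Khr(\overline L;\F)\Rightarrow H_*(C'(L)/X_1),\qquad\Kh(\overline L;\F)\Rightarrow H_*(C'(L)/X_1^2).\]
They respect the relative $\delta$-gradings, and they match the relative grading $j/2$ mod $2$ with the relative Alexander grading mod $2$.
\end{theorem}

The differential $d_r$ thus raises $h$ by $r$, lowers $\delta$ by one, and preserves $j/2$ mod $2$. Since it changes $j/2$ by $r-1$, it vanishes for even $r$.

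\begin{lemma}\label{lem:thinlink}
If $L$ has two components and $\Khr(L;\F)$ is thin, then $\HFL(L;\F)$ is thin and has dimension at most $2\dim\Khr(L;\F)$.
\end{lemma}

\begin{proof}
The complex $D=C'(L)/X_1$ is free over $\F[X_2]$, and $H_*(D/X_2)=\HFL(L)$. By Theorem \ref{thm:nahm}, $H_*(D)$ is thin of dimension at most $\dim\Khr(L;\F)$. Now use the long exact sequence of $0\to D\xrightarrow{X_2}D\to D/X_2\to0$. Its connecting map preserves $\delta$, because $\partial$ and $X_2$ both lower $\delta$ by one.
\end{proof}

A \emph{box} is a complex with four generators and differential
\[\partial x=Vy+Uy',\qquad\partial y=Uz,\qquad\partial y'=Vz.\]

\begin{lemma}\label{lem:thinknot}
Suppose $K$ is a knot with $\Khr(K;\F)$ thin of dimension $r$. Then $C(K)$ is the sum of the complex of $T(2,\pm(2|\tau|+1))$ and $b$ boxes, where $\tau=\tau(K)$ and
\[r=2|\tau|+1+4b,\qquad\left|\tfrac12\Delta_K''(1)-\tfrac12|\tau|(|\tau|+1)\right|\leq b.\]
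\end{lemma}

\begin{proof}
By Theorem \ref{thm:nahm}, $\HFK(K;\F)$ is thin, so its dimension is $\det(K)=r$. The decomposition is Petkova's structure theorem for thin knots \cite{Pet}. Each box contributes a term $\pm t^a(t-2+t^{-1})$ to $\Delta_K$, and hence $\pm1$ to $\frac12\Delta_K''(1)$. The torus knot contributes $\frac12|\tau|(|\tau|+1)$.
\end{proof}

\subsection{Annular Khovanov homology}
Let $J$ be a knot in the complement of an unknot $B$, and let $\lambda=|\lk(J,B)|$. Its annular Khovanov homology $\AKh(J)$ has a third grading $k$. There is a spectral sequence from $\AKh(J)$ to $\Kh(J)$ whose differentials raise $h$ by one, preserve $j$, and lower $k$ by positive even amounts.

The group $\AKh(J;\C)$ is a representation of $\mathfrak{sl}_2$, with weight $k$, and the action preserves $h$ and $j-k$ \cite{GLW}. Write $W_m$ for the irreducible representation of highest weight $m$.

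\begin{lemma}\label{lem:euler}
If $\lambda\geq2$, then $\AKh(J;\C)$ contains both $W_\lambda$ and $W_{\lambda-2}$.
\end{lemma}

\begin{proof}
The sum $\sum(-1)^ht^k\dim\AKh^{h,j,k}(J;\C)$ is the annular Jones polynomial at $q=1$, which is unchanged by crossing changes. We may therefore compute it on the closure of $\sigma_1\cdots\sigma_{\lambda-1}$. Resolving a crossing gives the Chebyshev recursion, so the sum is $t^\lambda+t^{-\lambda}$. This is the character of $W_\lambda$ minus that of $W_{\lambda-2}$.
\end{proof}

\begin{lemma}\label{lem:yang}
We have $\dim\Khr(J\cup B;\F)\leq\dim\AKh(J;\F)$. If $\AKh(J;\F)$ is supported in a single value of $\delta'=(j-k)/2-h$, then $\Khr(J\cup B;\F)$ is thin.
\end{lemma}

\begin{proof}
Yang \cite{Yang} constructs a spectral sequence from $\AKh(J;\F)$ to $\Khr(J\cup B;\F)$, and we need only follow a grading through it. It arises by filtering the reduced complex of $J\cup B$, based on $B$, by the resolutions $J_v$ of an annular diagram of $J$. It is therefore $\delta$-graded.

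Each $J_v\cup B$ is a connected sum of Hopf links, one for each essential circle, together with split unknots. So $\Khr(J_v\cup B)$ is a tensor product with one factor for each circle of $J_v$, and this is how the $E_1$ page is identified with the annular complex. The factor of an essential circle is homogeneous for both $\delta$ and $\delta'$. On the factor of a trivial circle, both gradings take the values $\pm\frac12$ and agree. Hence $\delta-\delta'$ is constant on each vertex of the cube. The edge maps are nonzero and lower both gradings by one, so the constant is the same at all vertices.
\end{proof}

Finally, we use the localization theorem of Stoffregen and Zhang, proved independently by Borodzik, Politarczyk, and Silvero.

\begin{theorem}[\cite{SZ,BPS}]\label{thm:sz}
Suppose $K$ has prime period $p$, with quotient $J$. Then for every $q$,
\[\dim\Kh^{*,q}(K;\Z/p\Z)\geq\sum_{p(j-k)+k=q}\dim\AKh^{*,j,k}(J;\Z/p\Z).\]
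\end{theorem}

\section{Knots with small Floer homology}\label{sec:small}

All coefficients in this section are rational.

\begin{proof}[Proof of Theorem \ref{thm:five}]
The group $\HFK(K,0)$ has odd dimension. By symmetry, $\HFK(K,g)$ has dimension one or two.

Suppose first that it has dimension two. Then $\HFK(K,0)\cong\Q$, and $\HFK(K)$ vanishes in Alexander gradings other than $0$ and $\pm g$. Baldwin and Sivek classified the genus one knots with $\dim\HFK(K,1)=2$, and all of them have total dimension $7$ or $9$ \cite[Theorem 1.2 and Table 1]{BS25}. So $g\geq2$, and $\HFK(K,g-1)=0$.

Let $d\geq d'$ be the Maslov gradings of the two top generators. The knot $K\#K$ has genus at least four. Its top group lies in Maslov gradings $2d$, $d+d'$, $2d'$, and its next-to-top group is zero. Theorem \ref{thm:ni-next}, applied in grading $2d$, forces $d'=d-1$.

The bottom generators of $\HFK(K)$ then have Maslov gradings $d-2g$ and $d-1-2g$. As $g\geq2$, no vertical arrow can join a top generator to a bottom one. Every vertical arrow therefore begins or ends at the middle generator, and $\partial^2=0$ prevents both from happening. So the vertical differential has rank at most one. But it must have rank two, a contradiction.

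Hence $K$ is fibered. Assume that $g\geq2$. By Theorem \ref{thm:ni-next} and symmetry, there is a basis
\[x_g,\quad x_{g-1},\quad x_0,\quad x_{1-g},\quad x_{-g},\]
indexed by Alexander grading, with Maslov gradings
\[d,\quad d-1,\quad e,\quad d+1-2g,\quad d-2g\]
for some $d$ and $e$. The only possible vertical arrows that avoid $x_0$ are $x_g\to x_{g-1}$ and $x_{1-g}\to x_{-g}$. At least one is present, since otherwise the vertical differential would again have rank at most one. Mirroring exchanges the two, so we may assume that the second is present. By symmetry, $\partial x_{g-1}$ then contains a nonzero multiple of $Ux_g$.

We claim that no vertical arrow leaves $x_g$. An arrow $x_g\to x_{g-1}$ would make the coefficient of $UVx_g$ in $\partial^2x_g$ nonzero, since there is no generator in Alexander grading $g+1$. Suppose instead that there is an arrow $x_g\to x_0$, so that $e=d-1$. The Maslov gradings of $x_0$ and $x_{1-g}$ then have the wrong parity to appear in $\partial x_{g-1}$, and that of $x_{-g}$ is too small. Thus $\partial x_{g-1}$ is a nonzero multiple of $Ux_g$, and $\partial^2=0$ gives $\partial x_g=0$. This contradiction proves the claim.

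It follows that $x_g$ generates the vertical homology, so $d=0$ and $\tau(K)=g$. The generator $x_{g-1}$ can only cancel against $x_0$, so $e=-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:six}]
The knots listed have $\dim\Kh=2,4,6,6$, respectively. Conversely, suppose $\dim\Kh(K)\leq6$. By \eqref{eq:dims} we have $m\leq2$, and $a_1=a_2=1$ if $m=2$. By \eqref{eq:dowlin}, $\dim\HFK(K)\leq1+2m\leq5$.

If $g(K)=0$ then $K$ is the unknot. If $g(K)=1$ then $K$ is fibered by Theorem \ref{thm:five}, so it is a trefoil or the figure eight. If $g=g(K)\geq2$, then Theorem \ref{thm:five} gives $\dim\HFK(K)=5$, so $m=2$. It also shows that, up to mirroring, $K$ is fibered with $\tau=g$, whence $s(K)=2g$. Now \eqref{eq:s} gives $g=2$, and so $\HFK(K)\cong\HFK(T(2,5))$ as bigraded vector spaces. Farber, Reinoso, and Wang proved that this implies $K=T(2,5)$ \cite{FRW}.
\end{proof}

\section{The granny knots}\label{sec:granny}

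\subsection{The monodromy}
We begin with two lemmas about pseudo-Anosov maps. For a fibered knot with fiber $\Sigma$, let $\Sigma_0\subset\Sigma$ be the piece of the Nielsen--Thurston decomposition that contains $\partial\Sigma$.

\begin{lemma}\label{lem:prongs}
Suppose $K\subset S^3$ is fibered with $\tau(K)=g(K)$, and that its monodromy is pseudo-Anosov on $\Sigma_0$. Then the invariant foliations have at least two prongs at $\partial\Sigma$, and these prongs are rotated nontrivially.
\end{lemma}

\begin{proof}
The monodromy is right-veering, so its fractional Dehn twist coefficient $c$ is positive \cite{HKM,KR}. Every fibered knot in $S^3$ has $|c|\leq\frac12$, by work of Gabai and of Kazez and Roberts \cite{KR}. Thus $c\notin\Z$, which says exactly that the prongs are permuted nontrivially.
\end{proof}

\begin{lemma}\label{lem:involution}
A pseudo-Anosov map $\psi$ of a closed genus two surface, or of a twice-punctured torus, commutes with a hyperelliptic involution that preserves its invariant foliations. In the second case the involution exchanges the punctures.
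\end{lemma}

\begin{proof}
This is standard; compare \cite{BHS}. The hyperelliptic class is central in both mapping class groups \cite[\S3.4]{FM}. Isotopic pseudo-Anosov maps are conjugate by a homeomorphism isotopic to the identity, so this class has a representative $\iota$ commuting with $\psi$. It preserves each invariant foliation and rescales the two measures by reciprocal factors. As $\iota^2$ is isotopic to the identity, these factors equal one. So $\iota^2$ is an isometry of the flat structure that is isotopic to the identity, and hence is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hfk-granny}]
Since $\Delta_K$ has a repeated root, $K$ is not a torus knot.

Suppose $K$ is hyperbolic, and let $\varphi$ be the pseudo-Anosov representative of its monodromy. By Lemma \ref{lem:prongs}, collapsing $\partial\Sigma$ to a point $p$ yields a pseudo-Anosov map $\hat\varphi$ of a closed genus two surface, and $p$ is a fixed point of index $+1$.

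The interior fixed points of $\varphi$ lie in distinct essential Nielsen classes \cite{JG}. By Theorem \ref{thm:ni-fixed}, there is at most one of them. On the other hand, the characteristic polynomial of $\hat\varphi$ on first homology is $(t^2-t+1)^2$, so its Lefschetz number is $2-2=0$. Therefore $\hat\varphi$ has exactly one fixed point $q\neq p$, and $q$ has index $-1$.

The involution $\iota$ of Lemma \ref{lem:involution} permutes the fixed points of $\hat\varphi$ and preserves their indices. So it fixes both $p$ and $q$. Join the images of $p$ and $q$ in the quotient sphere by an arc that avoids the other branch points. The preimage of this arc is a closed curve whose class in mod $2$ homology is nonzero and depends only on $\{p,q\}$. This class is fixed by $\hat\varphi$, so $\Delta_K(1)$ is even, a contradiction.

Thus $K$ is a satellite. Consider a companion $P$ determined by an essential torus. Since $K$ is fibered, $P$ is fibered, the winding number $w$ is positive, and $\Sigma$ meets the exterior of $P$ in $w$ copies of its fiber; see \cite{BZ}. Moreover, $\Delta_P(t^w)$ divides $\Delta_K(t)$. The roots of $\Delta_P(t^w)$ are invariant under multiplication by $w$th roots of unity, while those of $\Delta_K$ are $e^{\pm\pi i/3}$. So $w=1$. If $P$ had genus two, then the rest of $\Sigma$ would be an annulus and the torus would be boundary parallel. Hence $P$ is a trefoil.

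The JSJ piece of the exterior of $K$ that contains the boundary is a cable space, a composing space, or hyperbolic \cite{Bud}. It is not a cable space, because $w=1$. If it is a composing space, then $K$ is a sum of two trefoils, and $\tau(K)=2$ makes both right-handed, as desired.

Suppose finally that this piece is hyperbolic. Its fiber $\Sigma_0$ is obtained from $\Sigma$ by removing one or two once-punctured tori, and it carries a pseudo-Anosov map $\psi$. It is therefore not a pair of pants, so it is a torus with two holes. By Lemma \ref{lem:involution}, the two holes have the same number of prongs, and by Lemma \ref{lem:prongs} this number is at least two. The Euler--Poincar\'e formula now shows that the foliations extend without singularities over the closed torus. So $\psi$ extends to an Anosov map, whose action on homology has real eigenvalues. But the characteristic polynomial of this action is $\Delta_K/\Delta_P\doteq t^2-t+1$, a contradiction.
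\end{proof}

\subsection{From Khovanov homology to knot Floer homology}
After mirroring, we may assume in Theorem \ref{thm:granny} that $G$ is the positive granny knot. The group $\Kh(G;\F)$ lies on the two diagonals $\delta=\frac52$ and $\delta=\frac32$. On each of them its dimensions are as follows:
\[\begin{array}{c|ccccccc}
h&0&1&2&3&4&5&6\\\hline
\dim&1&0&2&2&1&2&1
\end{array}\]

\begin{proposition}\label{prop:tau}
If $\Kh(K;\F)\cong\Kh(G;\F)$ as bigraded vector spaces, then $\tau(K)\neq0$.
\end{proposition}

\begin{proof}
Consider the spectral sequence from $\Kh(K;\F)$ to $H=H_*(C'(\overline K)/X_1^2)$. Its differentials go from the diagonal $\delta=\frac52$ to the diagonal $\delta=\frac32$, and they raise $h$ by an odd number $r\geq3$.

A class on the lower diagonal with $h\in\{0,2,4\}$ supports no differential. It could only be hit from an odd homological degree at most $1$, and there are no classes in such degrees. These classes therefore survive. They span a space of dimension four, and they all have the same $j/2$ mod $2$. So $H$ has dimension at least four in some single grading $(\delta,\,A\bmod2)$.

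Suppose $\tau(K)=0$. By Lemma \ref{lem:thinknot}, $C(\overline K)$ is the sum of a single generator $x_0$ and two boxes, all in one $\delta$-grading. The generator contributes $x_0$ and $X_1x_0$ to $H$, which have different $\delta$-gradings. Each box contributes
\[y+y',\qquad z,\qquad X_1x,\qquad X_1y,\]
and these lie in four different gradings $(\delta,\,A\bmod2)$. So $H$ has dimension at most three in each grading, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:granny}]
Lemma \ref{lem:thinknot} applies with $r=9$, so $(|\tau|,b)$ is $(0,2)$, $(2,1)$, or $(4,0)$. Proposition \ref{prop:tau} excludes the first. The Jones polynomial gives $\frac12\Delta_K''(1)=2$, which excludes the last.

So there is one box, and by symmetry it is centered in Alexander grading $0$. The dimensions of $\HFK(K;\F)$ in Alexander gradings $2,1,0,-1,-2$ are then $1,2,3,2,1$. Hence $K$ is fibered of genus two, and $\Delta_K=(t-1+t^{-1})^2$ by thinness. Theorem \ref{thm:hfk-granny} shows that $K$ is $G$ or its mirror, and the Jones polynomial rules out the mirror.
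\end{proof}

\section{Thin links with two components}\label{sec:thin}

Throughout this section, $L=K_1\cup K_2$ is a link with $n=|\lk(L)|\geq1$ such that $H=\HFL(L;\F)$ is thin. The differential on $C(L)=H\otimes R$ is then
\[\partial=U_1u_1+V_1v_1+U_2u_2+V_2v_2,\]
where $u_i$ and $v_i$ are endomorphisms of $H$ that raise and lower $A_i$ by one and preserve the other Alexander grading. Since $\partial^2=0$, these four maps commute and square to zero.

Translate the Alexander gradings so that they are integers, and let $P(x,y)$ be the Poincar\'e polynomial of $H$. By (F1) and thinness, we can normalize $\Delta_L$ so that
\[P(x,y)=(1+x)(1+y)Q(x,y),\qquad Q(x,y)=\Delta_L(-x,-y).\]

\subsection{The Alexander polynomial}

\begin{lemma}\label{lem:positive}
The polynomials $(1+y)Q$ and $(1+x)Q$ have nonnegative coefficients.
\end{lemma}

\begin{proof}
Set $U_1=V_1=1$ and $U_2=V_2=0$. By (F2), the resulting differential $d=u_1+v_1$ on $H$ is acyclic. It preserves $A_2$, so it is acyclic on each row $N=\{A_2=b\}$. Write $N_a$ for the part of $N$ with $A_1=a$. The coefficient of $x^ay^b$ in $P/(1+x)$ is $\dim E-\dim O$, where
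\[E=N_a\oplus N_{a-2}\oplus\cdots,\qquad O=N_{a-1}\oplus N_{a-3}\oplus\cdots.\]

Let $f\colon O\to E$ be the restriction of $d$, and let $f'\colon E\to O$ be $d$ followed by the projection that discards $N_{a+1}$. Then $f'f=0$. An element of $\ker f$ equals $dm$ for some $m\in N$, and it is then the image under $f'$ of the component of $m$ in $E$. Therefore
\[\dim E\geq\rk f'+\rk f\geq\dim\ker f+\rk f=\dim O.\]
This proves the first claim, and the second is symmetric.
\end{proof}

\begin{proposition}\label{prop:monomials}
We have $\dim H\geq4n$. If equality holds, then
\[Q=\sum_{i=1}^nx^{a_i}y^{b_i},\]
where the $a_i$ are distinct, the $b_i$ are distinct, and all of the sums $a_i+b_i$ have the same parity.
\end{proposition}

\begin{proof}
Write $Q=\sum_aQ_a(y)x^a$. By Lemma \ref{lem:positive}, $Q_a(1)\geq1$ whenever $Q_a\neq0$. The Torres formula says that
\[\sum_a(-1)^aQ_a(-1)x^a=\Delta_L(x,1)\doteq(1+x+\dots+x^{n-1})\Delta_{K_1}(x).\]
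Modulo $x^n-1$, the right side equals $\epsilon(1+x+\dots+x^{n-1})$ for some sign $\epsilon$. So every residue class mod $n$ contains some $a$ with $Q_a\neq0$, and
\[\dim H=4\sum_aQ_a(1)\geq4n.\]

Suppose equality holds. Then each residue class contains exactly one such $a$, and this $a$ satisfies $Q_a(1)=1$ and $(-1)^aQ_a(-1)=\epsilon$. By the first equation and Lemma \ref{lem:positive}, $(1+y)Q_a=y^b+y^{b'}$ with $b'-b$ odd and positive. This gives $|Q_a(-1)|=b'-b$, so the second equation shows that $Q_a=y^b$ and $(-1)^{a+b}=\epsilon$.

Exchanging the two components shows that $n$ different powers of $y$ occur in $Q$. Hence the $b_i$ are distinct.
\end{proof}

\subsection{The case of equality}
Suppose now that $\dim H=4n$. Then $P$ is a sum of $n$ terms, supported on the squares
\[S_i=\{a_i,a_i+1\}\times\{b_i,b_i+1\}.\]
Call two squares \emph{adjacent} if $|a_i-a_k|=|b_i-b_k|=1$, and call the resulting connected components \emph{chains}. Since the $a_i$ are distinct and so are the $b_i$, each chain runs along a line of slope $\pm1$. Consecutive squares in a chain share exactly one corner.

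\begin{proposition}\label{prop:chain}
There is only one chain.
\end{proposition}

\begin{proof}
Suppose points of $S_i$ and $S_k$ coincide or are at distance one, with $i\neq k$. Then $|a_i-a_k|$ and $|b_i-b_k|$ are positive, have the same parity, and sum to at most $3$. So the squares are adjacent. The maps $u_i,v_i$ move bigradings by distance one, and hence $C(L)$ is a direct sum of complexes $C_\Gamma$, one for each chain $\Gamma$.

Fix $\Gamma$. We may assume that it has slope $+1$, the other case being a reflection of this one. Let $p$ be the generator at the upper right corner of its last square. Within $C_\Gamma$, the only generators at distance one from $p$ are a single generator $q_1$ to its left and a single generator $q_2$ below it.

We have $u_1p=0$, and so $u_1v_1p=v_1u_1p=0$. It follows that the equations $v_1p=q_1$ and $u_1q_1=p$ cannot both hold. We can thus choose $X_1\in\{U_1,V_1\}$ so that no arrow with coefficient $X_1$ begins or ends at $p$. Choose $X_2\in\{U_2,V_2\}$ in the same way.

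Set $X_1=X_2=1$ and the other two variables to zero. Then $p$ represents a nonzero homology class. This specialization is the quotient of the free complex $C_\Gamma[(X_1X_2)^{-1}]$ by a regular sequence, and such quotients preserve acyclicity. Therefore $C_\Gamma[(X_1X_2)^{-1}]$ has nonzero homology.

By (F3), the homology of $C(L)[(X_1X_2)^{-1}]$ is a localization of the domain $R/(U_1V_1+U_2V_2)$, so it is an indecomposable module. It is thus carried entirely by $C_\Gamma$. Localizing further, we see that $C_\Gamma$ carries all of the homology of $C(L)[(U_1V_1U_2V_2)^{-1}]$, which is nonzero. This cannot be true of two different chains.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
The inequality is Proposition \ref{prop:monomials}. In the case of equality, Proposition \ref{prop:chain} says that the $n$ squares form a single chain. After possibly reversing $K_2$, it has slope $-1$. Return to the symmetric normalization of the Alexander gradings. Then $H$ is supported where
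\[|A_1+A_2|\leq1\qquad\text{and}\qquad|A_1|\leq n/2.\]

By (F5), $L$ has a Seifert surface with $\chi\geq0$. No component of it is a disk, since $n\neq0$, so it is an annulus. By (F4), $g(K_1)+n/2\leq n/2$, so $K_1$ is unknotted. Thus $L$ bounds an unknotted annulus with $\pm n$ full twists, and is $T(2,\pm2n)$.
\end{proof}

Combining this with Lemma \ref{lem:thinlink} gives the following.

\begin{corollary}\label{cor:thin}
Suppose $L$ has two components, $n=|\lk(L)|\geq1$, and $\Khr(L;\F)$ is thin of dimension at most $2n$. Then $L$ is $T(2,\pm2n)$ as an unoriented link.\qed
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:even}]
The Jones polynomial shows that $L$ has two components and $|\lk(L)|=|n|/2$. The group $\Khr(L;\F)$ agrees with that of the alternating link $T(2,n)$, so it is thin of dimension $|n|$. By Corollary \ref{cor:thin}, $L$ is $T(2,\pm n)$ with some orientation. The distinct oriented links of this form have distinct Jones polynomials.
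\end{proof}

\section{Proof of Theorem \ref{thm:odd}}\label{sec:periodic}

After mirroring, we may assume that $n=2g+1\geq3$. Let $K$ be as in the theorem. By the universal coefficient theorem, $K$ and $T(2,n)$ have the same Khovanov homology over every field. It suffices to show that $K=T(2,r)$ for some $r$, since the Jones polynomial then gives $r=n$.

\begin{lemma}\label{lem:alexander}
The knot $K$ has genus $g$, and $\Delta_K(t)\doteq1-t+t^2-\dots+t^{n-1}$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:thinknot} gives $g=|\tau|+2b$, and the Jones polynomial gives $\frac12\Delta_K''(1)=\frac12g(g+1)$. Hence
\[b\geq\tfrac12g(g+1)-\tfrac12|\tau|(|\tau|+1)\geq g-|\tau|=2b.\]
So $b=0$, and $K$ has the knot Floer homology of $T(2,\pm n)$.
\end{proof}

Passing to a power of the rotation, we may assume that it has prime order $p$. Let $J$ and $B$ be the images of $K$ and of the axis in the quotient sphere, and let $\lambda=|\lk(J,B)|$. This number is prime to $p$ because $K$ is connected. Murasugi's congruence \cite{Mur} and Edmonds's inequality \cite{Edm} state that
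\begin{align}
\Delta_K(t)&\doteq\Delta_J(t)^p(1+t+\dots+t^{\lambda-1})^{p-1}\pmod p,\label{eq:murasugi}\\
2g(K)&\geq2p\,g(J)+(p-1)(\lambda-1).\label{eq:edmonds}
\end{align}

\begin{proposition}
If $p=2$, then $K=T(2,\pm n)$.
\end{proposition}

\begin{proof}
As $n$ is odd, $1+t+\dots+t^{n-1}$ is squarefree mod $2$. So \eqref{eq:murasugi} forces $\lambda=n$, and \eqref{eq:edmonds} then shows that $J$ is unknotted. Lemma \ref{lem:euler} and Theorem \ref{thm:sz} give
\[2n\leq\dim\AKh(J;\C)\leq\dim\AKh(J;\F)\leq\dim\Kh(K;\F)=2n.\]
Therefore $\AKh(J;\C)=W_n\oplus W_{n-2}$, and $\AKh(J;\F)$ has the same dimension as $\AKh(J;\C)$ in each trigrading. Each of the two summands lies in a single $h$ and a single $j-k$.

Consider the spectral sequence from $\AKh(J;\C)$ to $\Kh(J;\C)\cong\C^2$. Its differentials have total rank $n-1=\dim W_{n-2}$. They raise $h$ by one, so they all go from one summand to the other, in the same direction. They preserve $j$, so they all lower $k$ by the same amount $2r>0$, namely the difference between the two values of $j-k$.

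Every weight of $W_{n-2}$ is thus matched with a weight of $W_n$, and all of these weights are shifted by $2r$ in one direction. Considering the extreme weights shows that $r=1$. The differentials therefore preserve $\delta'=(j-k)/2-h$, and so the two summands have the same $\delta'$.

By Lemma \ref{lem:yang}, $\Khr(J\cup B;\F)$ is thin of dimension at most $2n$. Corollary \ref{cor:thin} now says that $J\cup B=T(2,\pm2n)$. In other words, $J$ is the closure of $(\sigma_1\cdots\sigma_{n-1})^{\pm1}$ with axis $B$. Its preimage $K$ is the closure of the square of this braid, which is $T(n,\pm2)$.
\end{proof}

\begin{proposition}
If $p$ is odd, then $K$ is the closure of a $2$-braid.
\end{proposition}

\begin{proof}
The group $\Kh(T(2,n);\Z/p\Z)$ is one-dimensional in each of the quantum gradings $n-2$, $n$, and $n+2$. The only other quantum gradings in which it is nonzero are $n+6,n+10,\dots,3n$.

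A summand $W_m$ of $\AKh(J;\C)$ has constant $j-k$. By Theorem \ref{thm:sz}, it contributes to $\Kh(K;\Z/p\Z)$ in $m+1$ consecutive odd quantum gradings. So $m\leq2$, and $W_2$ occurs at most once. By Lemma \ref{lem:euler}, $\lambda\leq2$. If $\lambda=1$, then \eqref{eq:murasugi} makes $\Delta_K$ a $p$th power mod $p$, up to a unit, contrary to Lemma \ref{lem:alexander}. Thus $\lambda=2$, and $\AKh(J;\C)$ has top grading $k=2$ and is one-dimensional there.

Xie's spectral sequence \cite{Xie} bounds the annular instanton homology $\AHI(J)$ by $\AKh(J;\C)$ in each grading $k$. Xie and Zhang \cite{XZ19} proved two facts about the top nonzero grading of $\AHI(J)$. First, it is the minimum of $2g(S)+|S\cap J|$ over Seifert surfaces $S$ for $B$ transverse to $J$, so it is at least $\lambda$. Second, if $\AHI(J)$ is one-dimensional in this grading, then $J$ is a closed braid with axis $B$. It follows that $J$ is a closed $2$-braid about $B$, and so $K$ is a closed $2$-braid as well.
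\end{proof}

In both cases $K=T(2,r)$ for some $r$, which completes the proof of Theorem \ref{thm:odd}.\qed

\end{document}
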